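\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sT}{\mathscr T}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Word growth of cocompact lattices]{Large deviations and purely exponential word growth for cocompact lattices in ${\rm SL}_d(\mathbb R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare word length with singular values on a cocompact lattice in ${\rm SL}_d(\R)$, $d\ge3$, for an arbitrary finite generating set. We show that the singular values of a uniformly chosen element of a word ball obey a large deviation principle whose rate function has a single zero. This gives a law of large numbers with exponentially small exceptional sets. We also show that the lattice has purely exponential growth. Both conclusions fail for lattices in $p$-adic groups.
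\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a cocompact lattice in $G={\rm SL}_d(\R)$, $d\ge3$, and let $S$ be a finite symmetric generating set of $\Gamma$. Write $|\gamma|$ for the word length, $S_n$ and $B_n$ for the sphere and the ball of radius $n$, and put $h=\lim_n(1/n)\log\#S_n$. The {\it Cartan projection} $\kappa(g)$ of $g\in G$ is the vector of logarithms of its singular values, in decreasing order. It lies in $\fa=\{z\in\R^d\colon\sum z_i=0\}$, and its norm is the displacement of the base point of the symmetric space under $g$. The Milnor--\v Svarc Lemma makes $\|\kappa(\gamma)\|$ comparable to $|\gamma|$, but says nothing about the distribution of $\kappa(\gamma)/|\gamma|$. This paper is about that distribution. Put
\[\rho(z)=\sum_{i<j}(z_i-z_j).\]
The number of $\gamma\in\Gamma$ with $\|\kappa(\gamma)-z\|\le1$ is $O(e^{\rho(z)})$.

\begin{theorema}
Let $\Gamma$ be a cocompact lattice in ${\rm SL}_d(\R)$, $d\ge3$, with any finite symmetric generating set. There is a convex lower semicontinuous function $I\colon\fa\to[0,+\infty]$ such that:
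\begin{itemize}
\item[(a)] For every open set $U\subset\fa$,
\[\liminf_{n\to\infty}\frac1n\log\frac{\#\{\gamma\in B_n\colon\kappa(\gamma)/n\in U\}}{\#B_n}\ge-\inf_UI,\]
and for every closed set the reverse inequality holds with $\limsup$.
\item[(b)] $I$ vanishes at exactly one point $\lambda$, and $\rho(\lambda)>h$.
\end{itemize}
\end{theorema}

Part (a) is soft, and is proved like the corresponding result of Sert for random matrix products \cite{Sert}. The content lies in (b), which has the following immediate consequence.

\begin{cor}[A law of large numbers]\label{LLN}
For every $\varepsilon>0$ there is $c>0$ such that for all large $n$,
\[\#\{\gamma\in B_n\colon\|\kappa(\gamma)-n\lambda\|>\varepsilon n\}\le e^{(h-c)n}.\]
\end{cor}

Since $\rho(\lambda)>h$, the typical elements of $B_n$ are exponentially sparse in the region of $G$ which they occupy. The same analysis determines the growth of $\Gamma$ up to a constant factor.

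\begin{theoremb}
Let $\Gamma$ be a cocompact lattice in ${\rm SL}_d(\R)$, $d\ge3$, with any finite symmetric generating set. There is $C>0$ such that for all $n\ge1$,
\[e^{hn}\le\#S_n\le\#B_n\le Ce^{hn}.\]
\end{theoremb}

Our starting point is the work of Jaerisch and Takahasi \cite{JT}. For Fuchsian groups with admissible fundamental domains, they obtained a large deviation principle comparing word length with displacement, whose rate function has a single zero. For hyperbolic groups, comparison theorems are due to Pollicott and Sharp \cite{PS} and Cantrell and Tanaka \cite{CT}. The analogue of Corollary~\ref{LLN} for linear representations of hyperbolic groups is due to Cantrell and Sert \cite{CS}, in answer to a question in \cite{KKS}, and the analogue of Theorem~B is due to Coornaert \cite{Coo}. For arbitrary word metrics on acylindrically hyperbolic groups, Ding and Yang \cite{DY} proved growth gaps, and they record purely exponential growth as unknown. These works rest on a Markov coding or on contracting elements, and neither tool is available here.

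Higher rank also brings a real obstruction. Some lattices in ${\rm PGL}_3(\mathbb Q_2)$ act simply transitively on the vertices of the building \cite{CMSZ}. For the natural generators one has $\#S_n\asymp n4^n$, and $\kappa(\gamma)/n$ spreads over a whole segment. The cause is that a flat contains many parallel word geodesics, so that a product $ab$ does not remember where $a$ ends. We prove that over $\R$, typical word geodesics have no parallel companions.

There are two steps. First, a parallel companion forces a product structure on the law of the endpoint of a geodesic in the flag variety. By sum-product theory this law then has full dimension, which means $h\ge\rho(\lambda)$. This step is modelled on the high entropy method of Einsiedler and Katok \cite{EK}, and borrows from the entropy arguments in \cite{Hoc,LL}. Second, we show that $h\ge\rho(\lambda)$ is impossible. Here we adapt an idea of Junk and Lacoin \cite{JL} on directed polymers: a rare and favourable block of logarithmic length can be located, and so inserting it at a random time gains entropy. Gains of this kind were also used by Pavlov \cite{Pav} and in \cite{DY}. We do not treat non-uniform lattices, and we do not claim that the coordinates of $\lambda$ are distinct.

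Section~2 collects preliminaries. Section~3 shows that spheres do not concentrate near subvarieties. Sections~4 and~5 carry out the second and the first step respectively. Theorem~A is proved in Section~6 and Theorem~B in Section~7.

\section{Preliminaries}
In Section~\ref{s-align} we multiply elements without cancellation, and in Section~\ref{s-part} we deduce polynomial bounds on partition functions. Section~\ref{s-shift} introduces a shift space of geodesic words. Section~\ref{s-tools} states the results we quote. The letters $C,c$ denote positive constants which may change from line to line.

\subsection{Aligned products}\label{s-align}
Let $K={\rm SO}(d)$, $\dist(g,g')=\|\kappa(g^{-1}g')\|$ and $\mathcal O=\{g\colon\dist(1,g)\le1\}$. For $z\in\fa$, let $e^z$ be the diagonal matrix with entries $e^{z_i}$, and put $\varpi_k(z)=z_1+\dots+z_k$. Then $\varpi_k(\kappa(g))=\log\|\Lambda^kg\|$ and $\rho=2\sum_k\varpi_k$. We fix a tiling of $\fa$ by unit cubes. For a polynomial map $\Phi$ from $G^k$ to a Euclidean space, put $\|\Phi\|=\max_{\mathcal O^k}|\Phi|$. The next two lemmas are a form of Quint's generic product \cite{Qui}.

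\begin{lemma}\label{connect}
Given $k,D,J$, there are a finite set $F\subset\Gamma$ and $c>0$ such that for any polynomial maps $\Phi_1,\dots,\Phi_J$ on $G^k$ of degree at most $D$, some $s\in F^k$ satisfies $|\Phi_j(s)|\ge c\|\Phi_j\|$ for all $j$.
\end{lemma}
\begin{proof}
We may assume that the $\Phi_j$ are scalar. As $G^k$ is irreducible, compactness gives $\|\prod\Phi_j\|\ge c\prod\|\Phi_j\|$. As $\Gamma$ is Zariski dense, the maximum over a suitable $F^k$ is a norm on the polynomials of degree at most $JD$. Choose $s$ maximizing $|\prod\Phi_j(s)|$, and use $|\Phi_j(s)|\le C\|\Phi_j\|$.
\end{proof}

Apply the lemma to exterior powers. For any $g_1,\dots,g_k$ we obtain {\it connectors} $s_i\in F$ with
\[\kappa(g_1s_1g_2\cdots s_{k-1}g_k)=\kappa(g_1)+\dots+\kappa(g_k)+O_k(1).\]
We call such a product {\it aligned}. By subadditivity its subproducts are aligned too. Put $\Delta(a,b)=\max_k\varpi_k(\kappa(a)+\kappa(b)-\kappa(ab))$.

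\begin{lemma}\label{flat}
If $ab=xe^zx'$ with $x,x'$ bounded and $z=\kappa(ab)+O(1)$, then $\dist(a,xe^{\kappa(a)})=O(\Delta(a,b)+1)$.
\end{lemma}
\begin{proof}
We may assume $x=x'=1$. The rows $r_i$ of $e^{-\kappa(a)}a$ satisfy $|r_1\wedge\dots\wedge r_k|\le1$. Since $a=e^zb^{-1}$ and $\|\Lambda^{d-k}b^{-1}\|=\|\Lambda^kb\|$, they also satisfy $|r_{k+1}\wedge\dots\wedge r_d|\le Ce^{\Delta(a,b)}$. The determinant is $1$, so the Hadamard--Fischer inequality gives $|r_k|\le|r_1\wedge\dots\wedge r_k||r_k\wedge\dots\wedge r_d|\le Ce^{\Delta(a,b)}$.
\end{proof}

Thus, given the value of an aligned product in $\Gamma$, an initial subproduct $a$ is determined up to $O(1)$ choices by the cube containing $\kappa(a)$. In particular we have the following {\it gluing property}. If $A,A'\subset\Gamma$ have Cartan projections in the cubes of $z,z'$, then $AFA'$ contains at least $c\,\#A\,\#A'$ elements with Cartan projections in one cube at bounded distance from $z+z'$.

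\subsection{Partition functions}\label{s-part}
For $p\in\R$ and $A\subset\Gamma$ put
\[V(\gamma)=\rho(\kappa(\gamma))-h|\gamma|,\qquad\Psi_p(A)=\sum_{\gamma\in A}e^{pV(\gamma)-h|\gamma|}.\]
Volume counting gives $\Psi_{-1}(B_n)\le Cn^{d-1}$. For $p\ge0$ the sequence $\Psi_p(S_n)$ is submultiplicative. Its exponential growth rate $Q(p)$ satisfies
\begin{equation}\label{poly}
e^{nQ(p)}\le\Psi_p(S_n)\le C_pn^{d-1}e^{nQ(p)}.
\end{equation}
For the upper bound, let $M_n$ be the maximum over cubes of the sum of $e^{p\rho(\kappa(\gamma))}$ over those $\gamma\in B_n$ with $\kappa(\gamma)$ in the cube. Gluing gives $M_{2n+C}\ge cM_n^2$, and iteration gives $cM_n\le e^{(n+C)(Q(p)+(1+p)h)}$. Taking $p=0$ in \eqref{poly}, we get
\[1\le u_n:=e^{-hn}\#S_n\le Cn^{d-1}.\]

\subsection{The shift of normal forms}\label{s-shift}
We identify $\gamma\in\Gamma$ with its lexicographically first geodesic word, called its normal form. Subwords of normal forms are normal forms. Let $\gamma_j$ be the prefix of length $j$, and put $\Delta_j(\gamma)=\Delta(\gamma_j,\gamma_j^{-1}\gamma)$. If $\gamma=awa'$ is aligned and $\gamma\in ke^{\kappa(\gamma)}K$ with $k\in K$, then subadditivity and Lemma~\ref{flat} give
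\begin{equation}\label{track}
\dist(aw_j,ke^{\kappa(a)+\kappa(w_j)})=O(\Delta_j(w)+1).
\end{equation}

Let $\Sigma\subset S^{\mathbb Z}$ be the set of sequences all of whose subwords are normal forms, and let $\sigma$ be the shift. For $\omega\in\Sigma$ put $\gamma_n=\omega_0\cdots\omega_{n-1}$. We write $H(\cdot)$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. Invariant probability measures on $\Sigma$ have entropy at most $h$, and those of entropy $h$ are called {\it maximal}. Their ergodic components are maximal, and they satisfy $H(\gamma_n)\ge hn$. For random words $w\in S_n$ with $n\to\infty$, we write $w\to m$ if their expected empirical measures converge to $m$. If $H(w)\ge hn-o(n)$, every such limit is maximal.

For $z\in\fa$, let $o_z$ be the flag formed by the subspaces ${\rm span}\{{\rm e}_i\colon z_i\ge r\}$, $r\in\R$. Let $m$ be ergodic. Its {\it Lyapunov vector} $\lambda=\lim\kappa(\gamma_n)/n$ is non-zero by the Milnor--\v Svarc Lemma. Oseledets' theorem gives transverse flags $\xi(\omega)\in Go_\lambda$ and $\eta(\omega)\in Go_{-\lambda}$, depending on the future and on the past respectively, which are multiplied by $\omega_0^{-1}$ under the shift. A {\it frame} is an $x\in G$ with $xo_\lambda=\xi$ and $xo_{-\lambda}=\eta$. It satisfies $\dist(\gamma_n,xe^{n\lambda})=o(n)$.

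\subsection{Quoted results}\label{s-tools}
Besides Margulis' arithmeticity theorem we use the following.
\begin{itemize}
\item[(R1)] \cite[Section~1.1 and Theorem~1.5]{GN} Let $\pi$ be a non-trivial finite-dimensional representation of $G$, and fix any norm on its endomorphisms. For some $c>0$, the number of $\gamma\in\Gamma$ with $\|\pi(\gamma)\|=e^t$ is $O(e^{-ct}\,{\rm vol}\{g\colon\|\pi(g)\|<e^t\})$.
\item[(R2)] \cite[Theorem~1.1]{BEG} For each $k$ there are $l$ and $c>0$ such that for smooth $\phi$ on $\Gamma\backslash G$ and $z_0,\dots,z_k\in\fa$ at mutual distance at least $r$,
\[\int\prod_{j=0}^k\phi(xe^{z_j})\,dx=\Big(\int\phi\Big)^{k+1}+O(e^{-cr}\|\phi\|_{C^l}^{k+1}).\]
\item[(R3)] \cite[Corollary~2.36]{TV} Let $U_n,W_n$ be subsets of an abelian group, of size $e^{O(n)}$, such that $u+w=u'+w'$ has at least $e^{-o(n)}\#U_n(\#W_n)^2$ solutions. Then there are subsets $U_n',W_n'$ of relative size $e^{-o(n)}$ with $\#(U_n'+W_n')\le e^{o(n)}\#U_n$.
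\item[(R4)] \cite{Bou}, \cite[Section~3]{BD} For $c>0$ there are $k$ and $\varepsilon>0$ with the following property. Let $|y|$ be large, and let $\mu_1,\dots,\mu_k$ be measures of mass at most $1$ on $[1/2,1]$ which give mass at most $r^c$ to intervals of length $r\in[|y|^{-1},|y|^{-\varepsilon}]$. Then $|\int e^{iyx_1\cdots x_k}d\mu_1\cdots d\mu_k|\le|y|^{-\varepsilon}$.
\item[(R5)] \cite{Raz} For $k\ge2$ there is a multilinear non-commutative polynomial with integer coefficients whose values on $k\times k$ matrices are scalar and not all zero.
\end{itemize}

\section{Non-concentration near subvarieties}
The aim of this section is the following estimate. In Section~\ref{s-arith} we reduce it to a bound on cosets of stabilizers. In Section~\ref{s-short} we treat stabilizers of short vectors, and in Section~\ref{s-nc} we finish the proof.

\begin{prop}\label{NC}
For each $D$ there are $C,c>0$ such that every non-zero polynomial map $\Phi$ on $G$ of degree at most $D$ satisfies
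\[\#\{\gamma\in S_n\colon|\Phi(\gamma)|\le e^{-Cn}\|\Phi\|\}\le Ce^{(h-c)n}.\]
\end{prop}

\subsection{Reduction to stabilizers}\label{s-arith}
By arithmeticity \cite[Chapter~IX]{Mar}, there is a connected adjoint $\mathbb Q$-simple group ${\bf G}$ with ${\bf G}(\R)={\rm PGL}_d(\R)\times U$, $U$ compact, and a homomorphism $\Gamma\to{\bf G}(\mathbb Q)$ whose first component is the natural map. Its image is Zariski dense and commensurable with ${\bf G}(\mathbb Z)$. By a {\it module} $E$ we mean the real points of a $\mathbb Q$-representation of ${\bf G}$, with a $\Gamma$-invariant lattice $E_{\mathbb Z}$ and a $K\times U$-invariant Euclidean norm for which the weight spaces of $\fa$ are orthogonal. We write $\gamma\star x$ for the action through ${\bf G}(\mathbb Q)$ and $gx$ for the action of $G$. The two actions of $\gamma$ differ by an isometry commuting with $G$.

Let $x'$ be the component of $x$ orthogonal to the space $E^G$ of $G$-fixed vectors. An integral vector in $E^G$ has a finite $\Gamma$-orbit, and so is fixed by ${\bf G}$. As $E^G$ is defined over a number field, Liouville's inequality gives $|x'|\ge c|x|^{-C}$ for non-fixed $x\in E_{\mathbb Z}$. Applying this to $\gamma\star x$ and using cocompactness, we get
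\begin{equation}\label{liou}
|gx'|\ge c|x|^{-C}\quad\text{for all }g\in G.
\end{equation}
For a non-trivial $\mathbb Q$-irreducible module $E$, let $f_E(n)$ be the maximum over non-zero rational $x,y$ of $e^{-hn}\#\{\gamma\in S_n\colon\gamma\star x=y\}$.

\begin{lemma}\label{reduce}
For $C$ large, the cardinality in Proposition~\ref{NC} is at most $Cn^Ce^{hn}\max_Ef_E(\lfloor cn\rfloor)^c$, where $E$ ranges over a finite list depending on $D$.
\end{lemma}
\begin{proof}
We may take $\Phi$ scalar. Replacing it by $\prod_{\zeta^d=1}\Phi(\zeta g)$, we may assume that it is a regular function on ${\bf G}$. Then $\Phi(\gamma)=\varphi(\gamma\star x_0)$, where $x_0$ is an integral vector of a fixed module $E$ spanned by its orbit, and $\varphi$ is a linear form with $|\varphi|\asymp\|\Phi\|$. By Cramer's rule, the vectors $\gamma\star x_0$ with $\gamma$ in the set in question lie in a proper rational subspace.

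Let $m_j(n)$ be the maximum of $e^{-hn}\#\{\gamma\in S_n\colon\gamma\star W\subset W'\}$ over proper rational subspaces $W,W'$ such that $W$ meets $\Gamma\star x_0$ and $\dim W'-\dim W\le j$. Write $\gamma\in S_{2n}$ as $ab$ with $a,b\in S_n$, and apply Cauchy--Schwarz in $a$. This leads to triples with $b\star W+b'\star W\subset a^{-1}\star W'$. Either $b\star W=b'\star W$, or the sum has larger dimension. Hence $m_j(2n)^2\le2u_n^3m_{j-1}(n)$. Also $m_j(n+n')\le u_{n'}m_j(n)$. It remains to bound $m_0$. As $W$ is not invariant, its primitive Pl\"ucker vector has a non-zero component in a non-trivial irreducible summand $E_i$ of $\Lambda^*E$. So $m_0\le2\max_if_{E_i}$.
\end{proof}

\subsection{Short vectors}\label{s-short}
Fix a module $E$. For $t\ge1$, let $\Gamma(t)$ be the set of $\gamma$ for which some non-fixed $x\in E_{\mathbb Z}$ satisfies $|x|,|\gamma\star x|\le e^t$.

\begin{lemma}\label{short}
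For every $\varepsilon>0$ we have $\Psi_0(\Gamma(t)\cap B_L)\le C_\varepsilon t^{d-1}L^\varepsilon$.
\end{lemma}
\begin{proof}
We begin with two observations. First, let $x\in K\cdot E_{\mathbb Z}$ be non-fixed with $|x|\le e^t$, and let $n$ range over the lower unipotent matrices in $\mathcal O$. We claim that for $C_1$ large, the weights $\chi$ with $\max_n|(n^{-1}x)_\chi|\ge e^{-C_1t}$ span $\fa^*$. Otherwise they vanish at some $v\ne0$ from a finite list, and so $|(\Ad(n)v)x'|=O(e^{-C_1t})$ for all $n$. If $v_k\ne v_{k+1}$, the span of the $\Ad(n)v$ contains all elementary matrices $E_{ij}$ with $j\le k<i$. The vectors orthogonal to $E^G$ and killed by these matrices are contracted by $e^{sa}$, $s>0$, where $a$ has $k$ entries $d-k$ followed by $d-k$ entries $-k$. Hence $|e^{sa}x'|\le e^{t-cs}+Ce^{Cs-C_1t}$. For $s$ a large multiple of $t$ and $C_1$ larger still, this contradicts \eqref{liou}.

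Second, for any seminorm $p$ on $E$, the finite values of $\log p(x)$ with $x\in E_{\mathbb Z}$, $|x|\le e^t$ are covered by $\dim E$ intervals of length $O(t)$. Indeed, any $\dim E+1$ such vectors satisfy a non-trivial integer relation with coefficients $e^{O(t)}$.

Now fix $k$. Let $g_1,\dots,g_k\in\Gamma(t)\cap B_L$, with vectors $x_i$. Put
\[a_i=s_0g_1\cdots s_{i-1}g_i,\qquad\gamma=a_ks_k,\qquad z_i=\kappa(g_1)+\dots+\kappa(g_i).\]
Let $\ell$ be the lower unipotent factor in the Gauss decomposition of $\gamma$. The leading minors of $\gamma$ are polynomials in $s=(s_0,\dots,s_k)$. So are the vectors $(\ell^{-1}a_ix_i)_\chi$, after multiplication by a fixed power of the product of these minors. For any $n$ as above, some $s\in\mathcal O^{k+1}$ gives $a_i=e^{z_i}k_i$ and $\gamma=e^{z_i}ne^{z_k-z_i}$, where $k_i\in K$ depends only on $g_i$. The minors are then $e^{\varpi_j(z_k)}$, which is their maximum up to a constant, and $\ell^{-1}a_ix_i=e^{z_i}n^{-1}k_ix_i$.

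By Lemma~\ref{connect} and the first observation, we can choose $s\in F^{k+1}$ so that the product is aligned, both unipotent factors of $\gamma$ are bounded, and for each $i$,
\[\log|(\ell^{-1}(a_i\star x_i))_\chi|=\chi(z_i)+O(t)\]
for a set of weights $\chi$ spanning $\fa^*$. The upper bound here comes from Lemma~\ref{flat}. Note that $a_i\star x_i=(a_{i-1}s_{i-1})\star(g_i\star x_i)$ and $|g_i\star x_i|\le e^t$. So, given $\gamma$, $s$ and $a_{i-1}$, the second observation leaves $O(t^{d-1})$ cubes for $z_i$, and hence $O(t^{d-1})$ choices of $a_i$. Therefore
\[\Psi_0(\Gamma(t)\cap B_L)^k\le C_kt^{(d-1)k}\Psi_0(B_{kL+C_k})\le C'_kt^{(d-1)k}L^d.\]
Take $k\ge d/\varepsilon$.
\end{proof}

\subsection{Proof of Proposition~\ref{NC}}\label{s-nc}
We first show that $f_E(n)$ decays faster than any power of $n$. Suppose that for some $C$ and arbitrarily large $n$, a set $Z=\{\gamma\in S_n\colon\gamma\star x=y\}$ has size at least $n^{-C}e^{hn}$. Take $\gamma$ uniform in $Z$ and put $x_t=\gamma_t^{-1}\star y$. Let $l=\lceil\log^2n\rceil$. For each $t\le n-l$ there are only $o(\#Z/n)$ possibilities for the parts of $\gamma$ outside $[t,t+l)$. So with probability tending to $1$, each such subword has at least three alternatives within $Z$, and then $x_t$ is fixed by a non-central element of $B_{2l}$.

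Let $F_j(x_t)$ be the common fixed space of the elements of $B_j$ which fix $x_t$. It is non-zero, decreases with $j$, and has an integral Pl\"ucker vector of norm $e^{O(j)}$. For $j\ge2l$ it is proper, and hence not invariant. Fix $\varepsilon$ small and $M$ large, and put $j_i=n^{\varepsilon^i}$. For some $1\le i\le M$, the probability that $F_{j_i}(x_t)\ne F_{j_{i+1}}(x_t)$, for uniform $t$, is at most $\dim E/M$.

Let $L\in[j_i/8,j_i/4]$ and $w=\gamma_t^{-1}\gamma_{t+L}$. Conjugation gives $F_{j+2L}(x_t)\subset w\star F_j(x_{t+L})$, and similarly with the two times exchanged. So with probability at least $1-\theta$, where $\theta=3\dim E/M$, the element $w$ maps $F_{j_{i+1}}(x_{t+L})$ onto $F_{j_{i+1}}(x_t)$. It then lies in $\Gamma(Cj_{i+1})$ for the module $\Lambda^*E$. Cutting $\gamma$ into words of length $L\le\sqrt n$ shows that $H(w)\ge hL-O(1)$. Together with $u_L\le CL^{d-1}$, this gives $\Psi_0(\Gamma(Cj_{i+1})\cap S_L)\ge cL^{-2d\theta}$. The sum over $L$ is at least $cj_i^{1-2d\theta}$, while Lemma~\ref{short} bounds it by $Cj_i^{d\varepsilon}$. This is a contradiction.

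By Lemma~\ref{reduce}, the proposition now holds with superpolynomial instead of exponential decay. Let $x\ne0$ be orthogonal to $E^G$, and write $\gamma\in S_L$ as $aw$ with $|w|=\lceil\sqrt L\rceil$. The polynomial map $w\mapsto awx$ has norm at least $ce^{cL}|x|$, by the Milnor--\v Svarc Lemma. So the proportion of $\gamma\in S_L$ with $|\gamma x|\le|x|$ is at most some $\varepsilon_L$ which is independent of $x$ and decays faster than any power.

Cut $\gamma\in S_{kL}$ with $\gamma\star x=y$ into $k$ words, and follow the norm of the component orthogonal to $E^G$. Either on the way from $x$ to $y$, or on the way back, at least half of the steps do not increase it. Hence $f_E(kL)\le2(2\varepsilon_L^{1/2}u_L)^k$. Fixing $L$ large gives exponential decay of $f_E$, and Lemma~\ref{reduce} completes the proof.\qed

\begin{cor}\label{defect}
For $1\le j\le n$ and $r\ge0$,
\[\#\{\gamma\in S_n\colon\Delta_j(\gamma)>r\}\le Cj^{d-1}e^{hn-cr}\max_{i\le n}u_i.\]
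Every maximal measure satisfies $\mathbb E\max_j\Delta_j(\gamma_n)=O(\log n)$.
\end{cor}
\begin{proof}
Write $\gamma=awb$ with $|a|=j$ and $|w|$ a small multiple of $r$, and apply Proposition~\ref{NC} to $w\mapsto\Lambda^k(awb)$. (If there is no room for $w$, then $\Delta_j(\gamma)\le r$.) It follows that $\sum_{S_n}\exp(c\max_j\Delta_j)\le Cn^Ce^{hn}$ for small $c$. Now use $H(\gamma_n)\ge hn$ and the inequality $H+\mathbb E\phi\le\log\sum e^\phi$.
\end{proof}

\section{The strict entropy inequality}
In this section we prove the next proposition. Section~\ref{s-crit} locates a critical exponent of the pressure $Q$, and Section~\ref{s-rare} derives a contradiction at that exponent.

\begin{prop}\label{drop}
The Lyapunov vector $\lambda$ of any ergodic maximal measure satisfies $\rho(\lambda)>h$.
\end{prop}

\subsection{The critical exponent}\label{s-crit}
The function $Q$ is convex and $Q(0)=0$. It is non-negative, by H\"older's inequality and the bound on $\Psi_{-1}$. Put $p_0=\sup\{p\ge0\colon Q(p)=0\}$.

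\begin{lemma}
We have $p_0<\infty$.
\end{lemma}
\begin{proof}
Suppose $Q\equiv0$. Then $V$ is bounded above. Otherwise repeated aligned squaring would give arbitrarily long $\gamma$ with $V(\gamma)\ge c|\gamma|$, against \eqref{poly} for large $p$. The representation $\pi=\bigotimes_k(\Lambda^k)^{\otimes2}$ has $\|\pi(g)\|=e^{\rho(\kappa(g))}$. So $|x|_*=\sup_\gamma e^{-h|\gamma|}|\pi(\gamma)x|$ is a norm, and the associated operator norm satisfies $\|\pi(\gamma)\|_*\le e^{h|\gamma|}$. The sequence
\[e^{-hn}\sum_{\gamma\in S_n}(e^{-hn}\|\pi(\gamma)\|_*)^p\]
is submultiplicative with growth rate $Q(p)=0$, so it is at least $1$. Letting $p\to\infty$, we find at least $e^{hn}$ elements with $\|\pi(\gamma)\|_*=e^{hn}$. The corresponding norm ball has volume $O(n^de^{hn})$, so this contradicts (R1).
\end{proof}

\subsection{Proof of Proposition~\ref{drop}}\label{s-rare}
Suppose $\rho(\lambda)\le h$. We construct a set $A$ of long words and a set $W$ of short rare words, and show that their alternating products violate \eqref{poly}.

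For small $\varepsilon>0$ we have $\Psi_{p_0-\varepsilon}(S_n)\ge cn^{-C\varepsilon}$. If $p_0>0$, this is \eqref{poly}. If $p_0=0$, Corollary~\ref{defect} gives $\mathbb E\rho(\kappa(\gamma_{2n}))\ge2\mathbb E\rho(\kappa(\gamma_n))-O(\log n)$. Hence $\mathbb EV(\gamma_n)\le O(\log n)$, and we use $\log\Psi_{-\varepsilon}(S_n)\ge H(\gamma_n)-hn-\varepsilon\mathbb EV(\gamma_n)$.

Thus $\Psi_{p_0-\varepsilon}(B_L)\ge cL^{1-C\varepsilon}$. The elements with $V<-2d\log L$ contribute $O(1)$, by the bound on $\Psi_{-1}$. Those with $V>(d/\varepsilon)\log L$ contribute $O(1)$, by \eqref{poly} at $p_0$. Fix $\varepsilon$ small. For each large $L$ we obtain a set $A\subset B_L$ on which $V$ varies by at most $1$, with
\[\Psi_{p_0}(A)\ge L^{3/4},\qquad\Psi_{-1}(A)\ge L^{-C_1}.\]

Let $M$ be a large constant and $p=p_0+1/(5M)$, so that $Q(p)>0$. For large $n$, choose $W\subset S_n$ with Cartan projections in the cube of a point $y$ and with $\Psi_p(W)\ge cn^{1-d}e^{nQ(p)}$. On $W$ we have $V=t+O(1)$ for some $t$. Since $\Psi_{p_0}(W)\le Cn^{d-1}$, we have $t\asymp n$. Put $L=\lfloor e^{t/M}\rfloor$. Then $n\asymp\log L$ and
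\[\Psi_{p_0}(W)\ge L^{-1/4},\qquad\Psi_{-1}(W)\le L^{-M/2}.\]

Let $k=3d$. For each tuple $(a_1,w_1,\dots,a_k,w_k)\in(A\times W)^k$ choose an aligned product $\gamma$. The {\it positions} of the tuple are the centres of the cubes containing the Cartan projections of the subproducts which precede the $w_i$. Given $\gamma$, the positions determine the tuple up to $O(1)$ choices. Call $\gamma$ {\it bad} if the positions of all the tuples with product $\gamma$ include $k+1$ points at mutual distance at least $C_2n$.

Take a smooth compactly supported $\psi\ge0$ on $G$, equal to $1$ on a large ball, and put
\[\phi(\Gamma g)=\sum_{\gamma\in\Gamma}\sum_{w\in W}\psi(\gamma g)\psi(w^{-1}\gamma ge^y).\]
Then $\int\phi\le C\Psi_{-1}(W)$ and $\|\phi\|_{C^l}\le e^{Cn}$. The set $\mathcal U(\gamma)=\{g\in\mathcal O\colon\dist(\gamma,ge^{\kappa(\gamma)})\le1\}$ has volume at least $ce^{-\rho(\kappa(\gamma))}$, and each $g$ lies in $O(L^{d-1})$ of these sets. By Lemma~\ref{flat}, $\phi(\Gamma ge^z)\ge1$ whenever $g\in\mathcal U(\gamma)$ and $z$ is a position of a tuple with product $\gamma$. Choose $C_2$ large, apply (R2), and sum over the possible positions. We find that the sum of $e^{-\rho(\kappa(\gamma))}$ over the tuples with bad product is at most
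\[L^{C_3}\Psi_{-1}(W)^{k+1},\]
where $C_3$ depends only on $d$. The sum over all tuples is comparable to $(\Psi_{-1}(A)\Psi_{-1}(W))^k$. So if $M>2(C_3+kC_1)$, the bad tuples carry a proportion $o(1)$ of the product weight $\Psi_{-1}$. The same holds for $\Psi_{p_0}$, because $V$ is nearly constant on $A$ and on $W$.

A product which is not bad comes from at most $(\log L)^C$ tuples. Since word length is subadditive,
\[\Psi_{p_0}(B_{2kL})\ge(\log L)^{-C}(\Psi_{p_0}(A)\Psi_{p_0}(W))^k\ge(\log L)^{-C}L^{3d/2}.\]
By \eqref{poly} the left side is $O(L^d)$, a contradiction.\qed

\section{Absence of product structure}
In Section~\ref{s-ext} we state the main proposition of this section. Assuming that it fails, we find a product structure in Section~\ref{s-prod} and linearize it in Section~\ref{s-lin}. Sections~\ref{s-alg} and~\ref{s-add} contain an algebraic and an additive lemma. In Section~\ref{s-full} we deduce full dimension, contrary to Proposition~\ref{drop}.

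\subsection{Transversal entropies}\label{s-ext}
Let $m$ be a maximal measure whose ergodic components all have Lyapunov vector $\lambda$, and fix $v\in\fa\setminus\R\lambda$. The points $(\lambda_i,v_i)\in\R^2$ are not collinear. So the {\it slopes} $(v_i-v_j)/(\lambda_i-\lambda_j)$, $\lambda_i\ne\lambda_j$, take at least two values. Let $\sT$ consist of one number from each gap between consecutive slopes. Put $z_t=v-t\lambda$, and $o^\pm=o_{-\lambda\pm\varepsilon v}$ for small $\varepsilon>0$. The flags $o^\pm$ refine $o_{-\lambda}$, and equal it if the $\lambda_i$ are distinct.

An {\it extension of $m$ of sign $\pm$} is a probability measure on $\Sigma\times Go^\pm$ with marginal $m$, invariant under $(\omega,\zeta)\mapsto(\sigma\omega,\omega_0^{-1}\zeta)$, such that $\zeta$ refines $\eta(\omega)$. Choose a frame $x$ with $xo^\pm=\zeta$, and put
\[q_t^\pm=xo_{\pm z_t},\qquad e_t^\pm=H(\omega_0\mid\omega_{<0},q_t^\pm),\qquad E^\pm=\frac1{\#\sT}\sum_{t\in\sT}e_t^\pm.\]
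The flag $q_t^\pm$ depends only on $(\xi,\zeta)$, continuously on the set of transverse pairs. The pair $(\eta,q_t^\pm)$ determines $\zeta$. Invariant sets are measurable with respect to $(\omega_{<0},\zeta)$, so $e_t^\pm$ is affine under ergodic decomposition.

\begin{prop}\label{noprod}
If $m$ is ergodic, then $E^++E^-<h$ for any two extensions of $m$ of opposite signs.
\end{prop}

For the rest of this section we suppose that two ergodic extensions satisfy $E^++E^-\ge h$.

Index the distinct points $(\lambda_i,v_i)$ by letters $a,b,\dots$, and let $\R^d=\bigoplus E_a$ be the corresponding splitting. Let $G_\lambda$ be the stabilizer of $o_\lambda$, with Lie algebra $\mathfrak p$. Put
\[\fn=\bigoplus_{\lambda_a>\lambda_b}\Hom(E_a,E_b)\simeq\mathfrak g/\mathfrak p,\qquad N=\exp\fn,\qquad D=\dim\fn.\]
We call the summands {\it blocks} $(a,b)$. According to their slopes, $\fn=\fn_{>t}\oplus\fn_{<t}$, with projections $P_t^+,P_t^-$. The stabilizers of $o_{z_t}$ and $o_{-z_t}$ in $N$ are $\exp\fn_{<t}$ and $\exp\fn_{>t}$. So $u\mapsto(uo_{z_t},uo_{-z_t})$ identifies $N$ with $No_{z_t}\times No_{-z_t}$. Let $\beta$ be the least positive difference $\lambda_a-\lambda_b$, and let $\fn_1$ be the sum of the blocks which realize it.

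We let $n\to\infty$ and put $\delta=e^{-\beta n/6}$. Estimates on random quantities are meant to hold with probability tending to $1$. Discarding the exceptional events changes the entropies below by $o(n)$. A vector or matrix is {\it tame} if its norm is at most $e^{o(n)}$. We write $[y]_r$ for the cell containing $y$ in a partition into cells of size $r$, and $H_\delta(Y)=H([Y]_\delta)$.

A random point $y$ of a compact irreducible real algebraic set is {\it spread} given $\mathcal A$ if, after discarding an event of probability $o(1)$,
\[\mathbb P\big(|\Phi(y)|\le r\max|\Phi|\ \big|\ \mathcal A\big)\le e^{o(n)}r^c\qquad(\delta\le r\le1)\]
for all non-zero polynomial functions $\Phi$ of bounded degree. Here $c>0$ may depend on the degree. We use the following properties.
\begin{itemize}
\item[(S1)] Suppose that for each $l=O(n)$ we have $y=w^{\pm1}y'$, where $w\in S_l$, $H(w\mid\mathcal A,y')\ge hl-o(n)$, and $y'$ is a tame translate of a fixed point with Zariski dense $G$-orbit. Then $y$ is spread given $\mathcal A$. Indeed, typical values of $w$ have conditional probability at most $e^{-hl+o(n)}$, and Proposition~\ref{NC} applies with $l\asymp\log(1/r)$.
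\item[(S2)] Spreadness survives further conditioning on data which carry $o(n)$ information about $[y]_{\delta^2}$, since the likelihood ratio is $e^{o(n)}$.
\item[(S3)] If $y$ is spread, and $y'$ is spread given $y$ in the fibre of a $K$-equivariant bundle, then $(y,y')$ is spread. To see this, apply the definition first to the fibrewise $L^2$-norm of $\Phi$.
\item[(S4)] At a spread point, a non-zero rational function and its inverse are tame. A non-constant one falls in a given interval of length $r\ge\delta$ with probability at most $e^{o(n)}r^c$.
\end{itemize}

\subsection{A product structure}\label{s-prod}
Each extension satisfies
\begin{equation}\label{noinfo}
H(\omega_0\mid\omega_{<0},\zeta)=h.
\end{equation}
Indeed, for $j\le n$ the matrix $\gamma_j^{-1}$ is conformal up to $e^{o(n)}$ on each graded piece of $\eta$. So $\omega_{<j}$ and $[\zeta]_{e^{-\varepsilon n}}$ determine $\gamma_j^{-1}\zeta$ up to $o(1)$. By the chain rule, $hn\le C\varepsilon n+nH(\omega_0\mid\omega_{<0},\zeta)+o(n)$.

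Let $T=Mn$ with $M$ a large constant. Errors of size $e^{-\beta T/2}$ stay far below $\delta^3$ even after applying words of length $O(n)$, and we call them {\it negligible}. Take samples $(\omega^\pm,\zeta^\pm)$ of the two extensions which agree on the window $[-T,T)$ and are conditionally independent given this window. Put
\[\cP_j^\pm=(\omega^\pm_{<j},\zeta^\pm),\qquad\cP=(\cP_0^+,\cP_0^-),\qquad b=\gamma_T.\]
By \eqref{noinfo}, each $\cP^\pm_{-T}$ carries $o(n)$ information about the window. By conditional independence, so does the pair. Hence the letters in any interval $J\subset[-T,T)$ have entropy at least $h|J|-o(n)$, given $\cP^+_{-T}$, $\cP^-_{-T}$ and the other letters of the window. In particular $I(b;\cP)=o(n)$. Up to a negligible error, $\xi(\omega^+)$ and $\xi(\omega^-)$ are one function $\xi$ of $b$.

\begin{lemma}\label{frame}
Up to a negligible error, $(\zeta^+,\zeta^-)=x_0(o^+,o^-)$ with $x_0$ tame and $\cP$-measurable. This pair is spread given $b$, and $\xi$ is spread given $\cP$.
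\end{lemma}
\begin{proof}
By \eqref{noinfo} and (S1), the flag $\zeta^+$ at time $-T$ is spread given the window and the other sample. So at that time, the flags which $\zeta^+$ and $\zeta^-$ induce on the graded pieces of $\xi$ are $e^{-o(n)}$-transverse. The cocycle is conformal up to $e^{o(n)}$ on these pieces, so the same holds at all times in the window. At times $O(n)$, the flags $\eta(\omega^\pm)$ are negligibly close to each other and $e^{-o(n)}$-transverse to $\xi$. This gives the first assertion at all such times. The other two now follow from (S1).
\end{proof}

We move $\zeta^-$ and $q_t^-$ by a negligible $\cP$-measurable rotation so that $\zeta^\pm=x_0o^\pm$ exactly. Then $\xi=x_0uo_\lambda$ with $u\in N$ tame, and $q_t^\pm=x_0uo_{\pm z_t}$ up to negligible errors.

\begin{lemma}\label{product}
For all $t\in\sT$ we have $I([q_t^+]_{\delta^3};[q_t^-]_{\delta^3}\mid\cP)=o(n)$.
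\end{lemma}
\begin{proof}
We drop the index $t$. Let $\nu^\pm$ be the law of $q^\pm$ given $\cP_0^\pm$. It is carried by $x_0No_{\pm z}$. By the ergodic theorem and \eqref{noinfo},
\[\mathbb P(\gamma_n\mid\cP_0^\pm)=e^{-hn+o(n)},\qquad\mathbb P(\gamma_n\mid\cP_0^\pm,q^\pm)=e^{-e^\pm n+o(n)}.\]
Specify $\gamma_n$ and also the cell $Z$ containing $\gamma_n^{-1}q^\pm$, in a partition with $e^{o(n)}$ cells. Typically the resulting event, intersected with the event where these estimates hold, still has conditional probability $e^{-hn+o(n)}$. Integrating over $q^\pm$ bounds this probability by $e^{-e^\pm n+o(n)}\nu^\pm(\gamma_nZ)$. Now $\gamma_n$ is $x_0ue^{n\lambda}$ times a tame matrix. So for fine enough cells,
\[\nu^\pm(x_0ue^{n\lambda}(N\cap\mathcal O)o_{\pm z})\ge e^{-(h-e^\pm)n-o(n)}.\]
Regard $\nu=\nu^+\times\nu^-$ as a measure on $N$. For a fixed bounded set $N_1\subset N$, it gives mass at least $e^{-(2h-e^+-e^-)n-o(n)}$ to the box $ue^{n\lambda}N_1e^{-n\lambda}$. These boxes have diameter at most $e^{-\beta n+o(n)}$. As $\Gamma$ is discrete, a point lies in the boxes of at most $e^{o(n)}$ values of $\gamma_n$. Each typical value has probability $e^{-hn+o(n)}$ given $\cP$. So for every set $U\subset N$, with $\delta^3$-neighbourhood $U'$,
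\[\mathbb P(u\in U,\text{ typical}\mid\cP)\le e^{(h-e^+-e^-)n+o(n)}\nu(U').\]
Taking $U=N$ gives $e_t^++e_t^-\le h$ for each $t$. By our assumption, equality holds for each $t$. At scale $\delta^3$, the joint law is therefore at most $e^{o(n)}$ times a product measure, which proves the lemma.
\end{proof}

\subsection{Linearization}\label{s-lin}
After a rotation depending on the cell $[\xi]_{\delta^2}$, we may assume that this cell is centred at $o_\lambda$. Write $\xi=\exp(\delta^2X)o_\lambda$, with $X\in\fn$ bounded. We say that $X$ {\it splits} along a tame idempotent $P$ if
\[H_\delta(PX)+H_\delta((1-P)X)\le H_\delta(X)+o(n).\]
This property survives conditioning on data which carry $o(n)$ information about $[X]_\delta$.

For $t\in\sT$, let $b'$ be a copy of $b$ which is conditionally independent of it given $(\cP,[q_t^+]_{\delta^3})$. Let $y_t^+$ be $q_t^-(b')$, rounded within $x_0No_{-z_t}$ to precision $\delta^2$. Define $y_t^-$ by exchanging the signs, and make all these choices independently given $(\cP,b)$. Put
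\[\Theta=(\cP,(y_t^\pm)),\qquad\theta=(\zeta^+,\zeta^-,(y_t^\pm)).\]
The parameter $\theta$ lies in an irreducible variety whose generic point has the form
\[\zeta^\pm=xo^\pm,\quad y_t^\pm=xa_t^\pm o_{\mp z_t},\qquad x\in G_\lambda,\quad a_t^\pm\in\exp(P_t^\mp\fn).\]
The {\it idempotents of $\theta$} are the conjugates, by the action of $x$ on $\mathfrak g/\mathfrak p$, of
\begin{equation}\label{idem}
P_t^\pm\quad\text{and}\quad P_t^\pm\Ad(a_t^\pm)P_{t'}^\pm\Ad(a_t^\pm)^{-1}\qquad(t,t'\in\sT,\ \pm(t'-t)>0).
\end{equation}
They are rational functions of $\theta$.

\begin{lemma}\label{split}
We have $I(\Theta;b)=o(n)$, and $\theta$ is spread given $b$. Given $(\Theta,[\xi]_{\delta^2})$, the vector $X$ splits along every idempotent of $\theta$.
\end{lemma}
\begin{proof}
Lemma~\ref{product} gives $I(y_t^\pm;b\mid\cP)=o(n)$. The first two assertions follow, using Lemma~\ref{frame}, (S2) and (S3).

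Write $\xi=x\exp(\delta^2Z)o_\lambda$, so that $Z=x^{-1}X+o(\delta)$. Given the conditioning, the cells $[q_t^\pm]_{\delta^3}$ and $[P_t^\pm Z]_\delta$ determine each other up to $e^{o(n)}$ choices. Given $\cP$, the same holds for $[\xi]_{\delta^2}$ and the pair $([q_t^+]_{\delta^2},[q_t^-]_{\delta^2})$. So by Lemma~\ref{product} and the chain rule, $Z$ splits along $P_t^+$.

Put $a=a_t^+$ and write $\xi(b')=xa\exp(\delta^2Z')o_\lambda$. The flags $q_t^+$ of $b$ and $b'$ agree to precision $\delta^3$. So, up to an error $e^{o(n)}\delta$,
\[P_t^+Z=P_t^+\Ad(a)P_{t'}^+Z'+P_t^+\Ad(a)P_{t'}^-Z'.\]
The two terms have mutual information $o(n)$ given $(\cP,[\xi(b')]_{\delta^2})$, by the previous paragraph applied to $b'$ and $t'$. Both are linear functions of $P_t^+Z$, about which $(\Theta,[\xi]_{\delta^2})$ carries only $o(n)$ further information. The first term is the image of $Z$ under the second idempotent in \eqref{idem}. Since $Z$ also splits along $P_t^+$, it splits along that idempotent. The other sign is symmetric.
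\end{proof}

\subsection{The algebra of idempotents}\label{s-alg}
Let $\mathfrak A\subset\End(\fn)$ be the real algebra generated by the idempotents of all $\theta$.

\begin{lemma}\label{algebra}
$\mathfrak A$ is a full real matrix algebra of size at least $2$, and $\mathfrak A\fn_1=\fn$. For some $t$, the idempotent $xP_t^+x^{-1}$ is not constant in $x\in G_\lambda$.
\end{lemma}
\begin{proof}
Suppose first that $\lambda$ takes two values and that $v$ is constant on one of its two eigenspaces. Then $\fn$ is an abelian algebra of rectangular matrices, and the idempotents are one-sided multiplications by projections of the other eigenspace. All conjugates of a non-trivial projection occur, so $\mathfrak A$ is the endomorphism algebra of that eigenspace. The lemma follows in this case.

In the remaining cases we show that $\mathfrak A=\End(\fn)$. The algebra contains the projection $\Pi_s$ onto the sum of the blocks of slope $s$. Differentiating at $x=1$ and at $a_t^\pm=1$, we find that it contains $\Pi_{s'}\ad(Y)\Pi_s$ for all $s\ne s'$ and all $Y\in\Hom(E_b,E_e)$, $b\ne e$. For $Y\in\fn$, one chooses $t$ between the slope of $Y$ and $s'$, and $t'$ between $s'$ and $s$.

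Such an operator has at most two non-zero components. One is a map $(a,b)\to(a,e)$ given by left multiplication by $Y$, and the other is a map $(e,a')\to(b,a')$ given by right multiplication by $-Y$. We call these components {\it moves}. There are moves in both directions between any two blocks which share their first or their second index, provided that the three points involved are not collinear.

We can choose $a_0$ with $\lambda_{a_0}$ maximal, $b_0$ with $\lambda_{b_0}$ minimal, and points $e,e'$ off the line $a_0b_0$ with $\lambda_e<\lambda_{a_0}$ and $\lambda_{e'}>\lambda_{b_0}$. By extremality, the moves $(a_0,b_0)\leftrightarrow(a_0,e)$ and $(a_0,b_0)\leftrightarrow(e',b_0)$ have no second component. Their composites generate all endomorphisms of the block $(a_0,b_0)$. If $\mathfrak A$ contains all endomorphisms of a block, then composing with its projection isolates the moves into and out of it. So $\mathfrak A$ contains all maps between that block and its neighbours.

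It remains to join each block $(a,b)$ to $(a_0,b_0)$ by moves. Suppose that $a$ is off the line $a_0b_0$. We pass through $(a,b_0)$, unless $a,b,b_0$ are distinct and collinear, in which case we pass through $(a_0,b)$. The case of $b$ off the line is symmetric. If both are on the line, one move replaces one of them by $e$.

Finally, some triangle of points gives a move with $Y\in\mathfrak p$. So the $P_t^+$ do not all commute with $G_\lambda$.
\end{proof}

\subsection{An additive lemma}\label{s-add}
Write $|A|$ for the number of $\delta$-cells meeting $A$, and $\lesssim$, $\approx$ for relations which hold up to a factor $e^{o(n)}$.

\begin{lemma}\label{absorb}
Let $A\subset\fn$ be bounded and $\delta$-separated. Let $P_1,\dots,P_J$ be tame idempotents with $|P_jA||(1-P_j)A|\lesssim|A|$. Suppose that $P_2$ on ${\rm im}\,P_1$ and $1-P_2$ on $\ker P_1$ have tame left inverses. Then there are $A',A''\subset A$ of size $\approx|A|$ with the following property. Let $R_1,\dots,R_l$ be fixed integer polynomials in the $P_j$ which lie in the two-sided ideal generated by $R_0=P_2(1-P_1)$. If $X'$ is uniform on $A'$, the $X_i''$ are uniform on $A''$, and all are independent, then
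\[H_\delta\Big(X'+\sum_{i=1}^lR_iX_i''\Big)\le\log|A|+o(n).\]
\end{lemma}
\begin{proof}
By dyadic pigeonholing and removal of small fibres, we may assume that each of the maps $P_1$, $1-P_1$, $R_0$ has fibres of comparable size on $A$ at scale $\delta$. The fibres of $P_1$ have size $\approx|(1-P_1)A|$, and $1-P_2$ is injective along them. So $|(1-P_2)A|\gtrsim|(1-P_1)A|$, whence $|P_2A|\lesssim|P_1A|$.

Put $U=P_2P_1A$ and $W=R_0A$. Each cell of $W$ has $\lesssim|(1-P_1)A|/|W|$ cells of $(1-P_1)A$ above it. So there are $\gtrsim|U||W|$ different pairs $(P_2P_1x,R_0x)$ with $x\in A$. Their sums lie in $P_2A$, which has size $\lesssim|U|$. By Cauchy--Schwarz and (R3), there are subsets $U',W'$ of comparable size with $|U'+W'|\lesssim|U|$. Let $A',A''$ be their preimages. The uniform variables $X',X''$ on them split along every $P_j$.

Say that a tame random vector $Y$, independent of $X'$, is {\it absorbed} if $H_\delta(X'+Y)\le H_\delta(X')+o(n)$. If $L\colon{\rm im}\,P_2\to{\rm im}\,P_1$ is the inverse of $P_2$, then $LR_0X''$ is absorbed, as one sees by splitting along $P_1$. We have four rules, all consequences of submodularity (compare \cite{Tao}).

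(i) A sum of independent absorbed vectors is absorbed, because
\[H_\delta(X'+Y+Z)-H_\delta(X'+Y)\le H_\delta(X'+Z)-H_\delta(X')+O(1).\]

(ii) If $Y$ and $Z$ are absorbed, so is $Y-Z$, even when they are dependent. Indeed, for each $\varepsilon>0$ some sum $\bar Z$ of at most $C/\varepsilon$ independent copies of $Z$ has $H_\delta(Z+\bar Z)\le H_\delta(\bar Z)+\varepsilon n$. Now use (i) and
\[H_\delta(X'+Y-Z)+H_\delta(\bar Z)\le H_\delta(X'+Y+\bar Z)+H_\delta(Z+\bar Z)+O(1).\]

(iii) If $Y$ is absorbed, so is $PY$ for $P=P_j$. Indeed, up to $o(n)$,
\[H_\delta(X'+Y)\ge H_\delta(PX'+PY)+H_\delta(X')-H_\delta(PX')\ge H_\delta(X'+PY),\]
where the last step uses the splitting of $X'$.

(iv) If $RX''$ is absorbed and $R$ is tame, so is $RP_jX''$. To see this, condition on $[(1-P_j)X'']_\delta$ and use the splitting of $X''$.

By (iii), $R_0X''=P_2LR_0X''$ is absorbed. By (ii)--(iv) each $R_iX''$ is absorbed, and (i) finishes the proof.
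\end{proof}

\subsection{Proof of Proposition~\ref{noprod}}\label{s-full}
We first check that $X$ is not concentrated. Write $\gamma_{\lfloor n/3\rfloor}=ke^{n\lambda/3}g$ with $k\in K$ and $g$ tame. By (S1), the flag $g\xi(\sigma^{\lfloor n/3\rfloor}\omega)=\exp(Y)o_\lambda$ is spread given $\gamma_{\lfloor n/3\rfloor}$. That word determines $[\xi]_{\delta^2}$ up to $e^{o(n)}$ choices. The map $\delta^{-2}\Ad(e^{n\lambda/3})$ has norm $1$ on $\fn$ and is the identity on $\fn_1$. Up to $o(\delta)$, the vector $X$ is the image of $Y$ under this map, followed by a rotation preserving $\fn_1$ and a translation. So, after discarding an event of probability $o(1)$, the law $\mu$ of $X$ given $[\xi]_{\delta^2}$ satisfies
\begin{equation}\label{frost}
\mu\{|\varphi(X)-s|\le r\}\le e^{o(n)}r^c\qquad(s\in\R,\ r\ge\delta)
\end{equation}
for all tame linear forms $\varphi$ whose restriction to $\fn_1$ has norm at least $e^{-o(n)}$. We round $X$ to precision $\delta$ and condition further on the dyadic size of its atom. This costs $O(\log n)$ information and preserves \eqref{frost}. Then $\mu$ is uniform up to a factor $2$ on a set $A_0$, which is a function of $b$.

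Take a large fixed number of copies of $\Theta$, conditionally independent given $b$. Together they carry $o(n)$ information about $b$, and their parameters are jointly spread. Given all of them, $X$ splits along all their idempotents, and its law has relative entropy $o(n)$ with respect to $\mu$. Passing to dyadic level sets of the laws of the projections, we obtain $A\subset A_0$ with $|A|\approx|A_0|$ and $|PA||(1-P)A|\lesssim|A|$ for all these idempotents $P$.

Divide the copies into groups numbered $0,\dots,k$. By Lemma~\ref{algebra}, for some $t$ and some sign the kernel of $xP_t^\pm x^{-1}$ is not constant. Let $P_1,P_2$ be this idempotent for two copies in group $0$. Generically $R_0=P_2(1-P_1)\ne0$, and by (S4) the hypotheses of Lemma~\ref{absorb} hold. Since $\mathfrak A$ is simple, there are monomials $R_1,\dots,R_l$ in the idempotents of group $0$, each containing the factor $R_0$, which generically span $\mathfrak A$. By Lemma~\ref{algebra} and (S4), for every unit form $\varphi$ some $\varphi\circ R_i$ satisfies \eqref{frost}.

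Let $f$ be the polynomial from (R5) for $\mathfrak A$. We can substitute monomials in all arguments but the first so that $f$ becomes a non-zero linear form $f_1$ on $\mathfrak A$. The forms $P\mapsto f_1(RPR')$, with $R,R'$ monomials, span $\mathfrak A^*$. So one of them is not constant on a family of idempotents. This gives an integer polynomial in idempotents whose value is a scalar, and is a non-constant rational function of the parameters. Let $\tau_j$ be its value on group $j$, and put $\tau=\tau_1\cdots\tau_k$.

Given $b$ and group $0$, the $\tau_j$ are independent and satisfy (S4). Choose $k$ as in (R4), and decompose the range of each $\tau_j$ dyadically. For each $\varepsilon>0$ we get $c'>0$ such that, after discarding the exceptional events,
\[|\mathbb Ee^{i\tau y}|\le\delta^{c'}\quad\text{for }\delta^{-\varepsilon/2}\le|y|\le e^{o(n)}\delta^{-1}.\]

Let $X_0,\dots,X_l$ be independent with law $\mu$, and put $Y=\sum_{i\ge1}R_iX_i$. Let $p(\tau)$ be the probability that two independent copies of $X_0+\tau Y$ fall in the same $\delta$-cell. Then
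\[p(\tau)\le C\delta^D\int_{|\varphi|\le1/\delta}|\hat\mu(\varphi)|^2\,\mathbb Ee^{i\tau\varphi(Y-Y^*)}\,d\varphi,\]
where $Y^*$ is an independent copy of $Y$. For $|\varphi|\ge\delta^{-\varepsilon}$, \eqref{frost} shows that $|\varphi(Y-Y^*)|\ge\delta^{-\varepsilon/2}$ outside an event whose probability is at most a positive power of $\delta$. Average over $\tau$ and use Plancherel's theorem. We get, for some $c''>0$ and with probability tending to $1$,
\[p(\tau)\le\delta^{D-2\varepsilon D}+\delta^{c''}/|A_0|.\]
On the other hand, Lemma~\ref{absorb} applies to the elements $\tau R_i$. The uniform measures on $A',A''$ are at most $e^{o(n)}\mu$, and a collision probability is at least $e^{-H_\delta}$. So $p(\tau)\gtrsim1/|A_0|$. It follows that $|A_0|\ge\delta^{-D+3\varepsilon D}$.

As $\varepsilon$ is arbitrary, $H([\xi]_{\delta^3})-H([\xi]_{\delta^2})=(D+o(1))\log(1/\delta)$. Summing over scales gives $H([\xi]_r)=(D+o(1))\log(1/r)$ as $r\to0$. But $\xi=k\exp(\Ad(e^{n\lambda})Y)o_\lambda$, with $Y\in\fn$ tame and $k\in K$ determined by $\gamma_n$. So for $r=e^{-Cn}$ with $C$ large, $\xi$ typically lies in one of $e^{(h-\rho(\lambda))n+o(n)}r^{-D}$ cells of size $r$. Hence $h\ge\rho(\lambda)$, which contradicts Proposition~\ref{drop}.\qed

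\section{Large deviations}
In Section~\ref{s-par} we show that parallel geodesics produce extensions with $E^++E^-\ge h$. In Section~\ref{s-uniq} we compare maximal measures, and in Section~\ref{s-A} we prove Theorem~A.

\subsection{Parallel geodesics}\label{s-par}
Here $m,m'$ are maximal measures whose ergodic components all have Lyapunov vector $\lambda$, and $v\notin\R\lambda$. We pass to subsequences freely.

\begin{lemma}\label{limit}
Let $w\in S_n$ and $x\in G$ be random, with $w\to m$, $\dist(1,x)=o(n)$ and $\dist(w,xe^{n\lambda})=o(n)$. For either sign there is an extension of $m$ with the following property. If $t\in\sT$ and the data $\mathcal C_j$ determine $w_j^{-1}xo_{\pm z_t}$ up to $o(1)$ for all but $o(n)$ indices $j$, then
\[\sum_{j<n}H(w_{j+1}\mid w_j,\mathcal C_j)\le e_t^\pm n+o(n).\]
\end{lemma}
\begin{proof}
For uniform $j$, take a limit of the joint law of $\sigma^jw$ and the flags $w_j^{-1}xo_\lambda$, $w_j^{-1}xo^\pm$, $w_j^{-1}xo_{\pm z_t}$. The limit is invariant. Consider the $k$-dimensional member of the first flag. The logarithm of its volume expansion under $\omega_0^{-1}$ is a continuous function, and by telescoping its integral is $-\varpi_k(\lambda)$. By Oseledets' theorem this is the least possible exponent of a $k$-plane, and it is attained only by the member of $\xi$. So the first flag is $\xi$. In the same way, in backward time, the second flag refines $\eta$, and so defines an extension. By continuity the remaining flags are the $q_t^\pm$.

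Approximate $e_t^\pm$ by conditioning on finitely many past letters and on a finite partition of the flag variety with null boundaries. The claim follows from weak convergence and the concavity of conditional entropy.
\end{proof}

\begin{lemma}\label{parallel}
Let $R\to\infty$ and $R/n\to0$. Let $w,w'\in S_n$, $g\in\Gamma$ and $x\in G$ be random, with $w\to m$, $w'\to m'$ and $H(w)\ge hn-o(n)$. Suppose that uniformly for $0\le j\le n$,
\[\dist(w_j,xe^{j\lambda})=o(R),\qquad\dist(gw_j',xe^{j\lambda+Rv})=o(R).\]
Then $E^++E^-\ge h$ for some extension of $m$ of sign $+$ and some extension of $m'$ of sign $-$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{limit} to $(w,x)$ and to $(w',x')$, where $x'=g^{-1}xe^{Rv}$. Fix $t$, and put $j'=j-\lfloor tR\rfloor$ and $g_j=w_j^{-1}gw'_{j'}$. Then $g_j=\alpha e^{Rz_t}\alpha'$, where $\alpha=w_j^{-1}xe^{j\lambda}$ and $\alpha'$ have norm $e^{o(R)}$. So the singular flags of $g_j$ and $g_j^{-1}$ determine $w_j^{-1}xo_{z_t}$ and $(w'_{j'})^{-1}x'o_{-z_t}$ up to $o(1)$.

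Reveal $g$ and the first $O(R)$ letters of both words. Then reveal one letter of each word at a time, and finally the remaining $O(R)$ letters. At each step $g_j$ is known. Hence
\[hn-o(n)\le H(w,w',g)\le O(R)+(e_t^++e_t^-)n+o(n).\qedhere\]
\end{proof}

\subsection{Comparison of maximal measures}\label{s-uniq}
\begin{prop}\label{unique}
Any two ergodic maximal measures $m_1,m_2$ have the same Lyapunov vector $\lambda$. Moreover, for any $v\notin\R\lambda$ and any ergodic extension of $m_1$, there is an extension of $m_2$ of the same sign for which $E^\pm$ is at least as large.
\end{prop}
\begin{proof}
Let $k=2d$ and $L\to\infty$. Choose independent lengths $L_1,\dots,L_k$ uniformly in $[L,2L]$. Choose independent words $g_i$ of length $L_i$, sampled alternately from $m_1$ and $m_2$. Let $\gamma$ be their aligned product, with connectors $s$. Then
\[H(g_1,\dots,g_k)\ge h\,\mathbb E\sum L_i+k\log L,\qquad H(\gamma,s)\le h\,\mathbb E\sum L_i+d\log L+O(1).\]
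So for some $i<k$ we have $H(g_i\mid\mathcal D)\ge\frac12\log L$, where $\mathcal D=(\gamma,s,g_1,\dots,g_{i-1})$. By Lemma~\ref{flat}, the cube of $\kappa(g_i)$ has the same conditional entropy up to $O(1)$.

Put $\varepsilon=1/(8d)$ and let $C_0$ be a large integer. The scales below $L^\varepsilon$ and above $L^{1-\varepsilon}$ contribute less than $\frac14\log L$. So for some $R\in[L^\varepsilon,L^{1-\varepsilon}]$,
\[H([\kappa(g_i)]_{R/C_0}\mid\mathcal D,[\kappa(g_i)]_R)\ge\tfrac14\log C_0.\]
Take a second sample $(g_j')$, conditionally independent of the first given $\mathcal D$ and $[\kappa(g_i)]_R$. For $C_0$ large, Fano's inequality shows that the two cells of size $R/C_0$ are neither equal nor adjacent, with probability bounded below. Hence there are $v_0\ne0$ and events $\mathcal E$ on which
\[\kappa(g_i')-\kappa(g_i)=Rv_0+o(R).\]
The probability of $\mathcal E$ may be taken to decay as slowly as we wish, so that the laws of large numbers below survive conditioning on it. We now condition on $\mathcal E$.

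Let $n/R\to\infty$ slowly. Let $\lambda'$ and $\lambda''$ be the Lyapunov vectors of the measures used for $g_i$ and $g_{i+1}$. By Corollary~\ref{defect}, all the defects $\Delta_j$ inside our words are $o(R)$. Apply \eqref{track} to both factorizations of $\gamma$. By Kingman's theorem, the first $n$ letters of $g_{i+1}$ and of $g_{i+1}'$ follow two lines of direction $\lambda''$ in one flat, up to $o(R)$, and their starting points differ by $Rv_0$. By the ergodic theorem and the Shannon--McMillan--Breiman theorem, these words satisfy the other hypotheses of Lemma~\ref{parallel}, with $m=m'$ ergodic. So Proposition~\ref{noprod} forces $v_0\in\R\lambda''$. The last $n$ letters of $g_i$ and $g_i'$ give $v_0\in\R\lambda'$ in the same way.

Exchanging the samples if necessary, we have $v_0=\tau'\lambda'=\tau''\lambda''$ with $\tau',\tau''>0$. The first $\tau''R$ letters of $g_{i+1}$ and the last $\tau'R$ letters of $g_i'$ are then geodesics whose endpoints agree up to $o(R)$. So $\tau'=\tau''$ and $\lambda'=\lambda''$.

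Now put $n=\lfloor\tau'R\rfloor$. We have found words $w,w'\in S_n$, with laws $m_1,m_2$ before conditioning, such that on $\mathcal E$ we have $w=gw'g'$ with $|g|,|g'|=o(n)$. Extend $w$ to a sample $(\omega,\zeta)$ of the given extension of $m_1$, with frame $x$. By the ergodic theorem $\mathbb P(w\mid\omega_{<0},q_t^\pm)=e^{-e_t^\pm n+o(n)}$. Since $\mathbb P(\mathcal E)\ge e^{-o(n)}$, after conditioning we still have
\[e_t^\pm n-o(n)\le H(w\mid q_t^\pm)\le H(w'\mid g,q_t^\pm)+o(n).\]
Lemma~\ref{limit}, applied to $(w',g^{-1}x)$ with $\mathcal C_j=(g,q_t^\pm)$, gives the required extension of $m_2$.
\end{proof}

From now on $\lambda$ denotes the common Lyapunov vector. Propositions~\ref{noprod} and~\ref{unique}, with ergodic decomposition, yield the following.

\begin{cor}\label{allpairs}
For any $v\notin\R\lambda$, any two maximal measures, and any extensions of them of opposite signs, we have $E^++E^-<h$.
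\end{cor}

\subsection{Proof of Theorem~A}\label{s-A}
For $y\in\fa$ put
\[\psi(y)=\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\log\#\{\gamma\in B_n\colon\|\kappa(\gamma)/n-y\|<\varepsilon\}.\]
Take a large $n_0$, and a cube near $n_0y$ which nearly realizes this rate. Repeated use of the gluing property shows that $\limsup$ may be replaced by $\liminf$. Gluing two such sets shows that $\psi$ is concave. As $\kappa(\gamma)/n$ is bounded on $B_n$, part (a) follows with $I=h-\psi$, by \cite[Theorem~4.1.11]{DZ}. In particular $I$ has a zero.

Let $I(y)=0$. Then there are random $\gamma\in S_n$, with $n\to\infty$, such that $H(\gamma)\ge hn-o(n)$, $\kappa(\gamma)/n\to y$, and $\gamma\to m$ for a maximal measure $m$. Put $y_L=(1/L)\int\kappa(\gamma_L)\,dm$. Proposition~\ref{unique} gives $y_L\to\lambda$, and subadditivity gives $\varpi_k(y)\le\varpi_k(y_L)$.

For the reverse inequality, cut $\gamma$, with a random offset, as $b_0w_1b_1w_2\cdots$, where $|b_i|=L$ and $|w_i|=l=\lceil\sqrt L\rceil$ except at the ends. Let $a_i$ be the prefix which precedes $w_i$. By the chain rule and $u_L\le CL^{d-1}$, the average of $H(w_i\mid a_i,b_i)$ is at least $hl-O(\log L)$. So Proposition~\ref{NC} shows that
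\[\|\Lambda^k(a_iw_ib_i)\|\ge e^{-Cl}\|\Lambda^ka_i\|\|\Lambda^kb_i\|\]
fails with average probability $O((\log L)/l)$. When it fails, it still holds with $e^{-CL}$ in place of $e^{-Cl}$. Summing the logarithms gives $\varpi_k(y)\ge\varpi_k(y_L)-O(L^{-1/2}\log L)$. Hence $y=\lambda$. Together with Proposition~\ref{drop}, this proves (b).\qed

\section{Purely exponential growth}
In Section~\ref{s-comp} we show that words with a parallel companion are exponentially rare. In Section~\ref{s-B} we deduce Theorem~B.

\subsection{Words with a companion}\label{s-comp}
For each $\varepsilon>0$, only an exponentially small proportion of the words in $S_n$ have empirical measure $\varepsilon$-far from the maximal measures. Otherwise we could select $e^{hn-o(n)}$ words whose empirical measures converge to a non-maximal measure. By this and Corollary~\ref{LLN}, there is a sequence $\varepsilon_n\to0$ such that all but $O(e^{hn-\sqrt n})$ words $w\in S_n$ are {\it regular}. This means that $\|\kappa(w)-n\lambda\|\le\varepsilon_nn$, and that the empirical measure of $w$ is $\varepsilon_n$-close to a maximal measure.

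Fix a small $\varepsilon_*>0$. For integers $M,R$, let $Z(M,R)$ be the set of $w\in S_{MR}$ for which there are a regular $w'\in S_{MR}$, $g\in\Gamma$, $x\in G$, and $v\in\fa$ with $\|v\|\le2$ and at distance at least $\varepsilon_*$ from $\R\lambda$, such that
\begin{equation}\label{comp}
\dist(w_j,xe^{j\lambda})\le\frac RM,\qquad\dist(gw_j',xe^{j\lambda+Rv})\le\frac RM\qquad(0\le j\le MR).
\end{equation}

\begin{lemma}\label{rare}
For every sufficiently large $M$, we have $\#Z(M,R)\le e^{hMR-R}$ for all large $R$.
\end{lemma}
\begin{proof}
Otherwise the bound fails along a sequence with $M,R\to\infty$. Put $n=MR$. Take $w$ uniform in a subset of $Z(M,R)$ of size $e^{hn-o(n)}$ on which $v$ converges. Both $w$ and its companion $w'$ converge to maximal measures, the latter because it is regular. Lemma~\ref{parallel} then contradicts Corollary~\ref{allpairs}.
\end{proof}

\subsection{Proof of Theorem~B}\label{s-B}
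Fix a large $M$ as in Lemma~\ref{rare}, and put $U_n=\max_{i\le n}u_i$. Suppose that $U_n$ is unbounded, and let $n$ be large with $u_n=U_n$. For any $Z\subset S_j$, the proportion of $b\in S_n$ with $b_j\in Z$ is at most $e^{-hj}\#Z$. Let $A$ be the set of $b\in S_n$ such that for all $j\in[j_0,n]$,
\begin{itemize}
\item $b_j$ is regular and $\Delta_j(b)\le\sqrt j$;
\item $b_j\notin Z(M,j/M)$ whenever $M$ divides $j$.
\end{itemize}
By Corollary~\ref{defect} and Lemma~\ref{rare}, the excluded proportions are summable in $j$, uniformly in $n$. So $\#A\ge\#S_n/2$ for a suitable constant $j_0$. Choose a connector $s$ such that $asb$ is aligned for at least $c(\#S_n)^2$ pairs $(a,b)\in S_n\times A$.

Suppose that $asb=a'sb'$ for two such pairs. We claim that $R=\lfloor\|\kappa(a')-\kappa(a)\|\rfloor$ is bounded independently of $n$. Suppose that it is large, and put $v=(\kappa(a')-\kappa(a))/R$. Since $\kappa(a')-\kappa(a)=\kappa(b)-\kappa(b')+O(1)$ and $b,b'$ are regular, we have $MR\le n$. By \eqref{track} and the definition of $A$, the words $w=b_{MR}$ and $w'=b'_{MR}$ satisfy \eqref{comp} with $g=(as)^{-1}a's$, and even with errors $o(R)$.

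As $w\notin Z(M,R)$, the vector $v$ lies within $\varepsilon_*$ of some $\tau\lambda$. Exchanging the two pairs if necessary, we have $\tau\ge1/(2\|\lambda\|)$. For $j=\lfloor\tau R\rfloor$ it follows that $\dist(asb_j,a's)\le\varepsilon_*R+o(R)$. By the Milnor--\v Svarc Lemma,
\[n=|b'|\le n-j+C\varepsilon_*R+o(R).\]
This is false when $\varepsilon_*$ is small and $R$ is large, which proves the claim.

By Lemma~\ref{flat}, the map $(a,b)\mapsto asb$ has bounded multiplicity on our pairs. Hence $\#B_{2n+C}\ge c(\#S_n)^2$, and so
\[U_{2n+C}\ge cU_n^2.\]
As $U_n$ is non-decreasing, this holds for all large $n$. Starting from an $n$ with $cU_n>1$ and iterating, we find that $U_n$ grows exponentially. This contradicts $u_n\le Cn^{d-1}$. So $u_n$ is bounded, and Theorem~B follows since $h>0$.\qed

\end{document}
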